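\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}\newcommand{\OO}{\mathcal O}\newcommand{\CF}{\mathcal F}
\newcommand{\CX}{\mathcal X}\newcommand{\CN}{\mathcal N}\newcommand{\bL}{\mathbf L}
\newcommand{\sM}{\mathscr M}\newcommand{\sL}{\mathscr L}\newcommand{\sT}{\mathsf T}
\newcommand{\sq}{\mathsf q}\newcommand{\fm}{\mathfrak m}\newcommand{\fo}{\mathfrak o}
\newcommand{\fN}{\mathfrak N}\newcommand{\eps}{\epsilon}\newcommand{\rb}{\bar\rho}
\newcommand{\ad}{\mathrm{ad}}\newcommand{\ur}{\mathrm{ur}}\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Ta}{\mathrm{Ta}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Hom}{Hom}
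\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Frob}{Frob}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{The exact divisibility of Heegner points for arbitrary reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kolyvagin's non-vanishing conjecture for derived Heegner classes, and W.~Zhang's conjectural formula for their divisibility index, for every elliptic curve $E/\Q$, every prime $p\ge5$ at which the mod $p$ Galois representation is surjective, and every imaginary quadratic field $K$ satisfying the generalized Heegner hypothesis. The reduction of $E$ at $p$ is arbitrary, $p$ may be split, inert or ramified in $K$, and $p$ may divide the Tamagawa numbers. The same formula is proved for newforms of weight two with large residual image.
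\end{abstract}

\tableofcontents

\section{Introduction}

Fix an elliptic curve $E$ over $\Q$, a prime $p\ge5$, and an imaginary quadratic field $K$ whose discriminant $-D$ is prime to the conductor $N$ of $E$. Let $N^+$ and $N^-$ be the parts of $N$ supported on the primes that are split and inert in $K$, and assume that
\begin{equation}\tag{Heeg}\label{heeg}
\text{$N^-$ is a squarefree product of an even number of primes.}
\end{equation}
Heegner points on the Shimura curve of level $(N^+,N^-)$, mapped to $E$ by a parametrization of minimal degree, give Kolyvagin's classes $c_n(m)\in H^1(K,E[p^n])$. Kolyvagin \cite{Ko} conjectured that the collection $\kappa^\infty$ of all these classes is non-zero.

For good ordinary $p$, W.~Zhang \cite{Z1} showed under ramification hypotheses that even the collection $\kappa$ of the classes $c_1(m)$ is non-zero. Skinner and Zhang \cite[Thm.~1.3]{SZ} did the same for $p\,\|\,N$. They assume that $p$ splits in $K$, that $E[p]$ is not finite at $p$, and that the $\mathfrak L$-invariant has valuation one in the split multiplicative case. They also assume that $E[p]$ is irreducible and ramified at enough primes, which forces the representation $\rb_{E,p}:G_\Q\to\GL_2(\F_p)$ to be surjective. In this paper only the surjectivity is kept. For multiplicative primes the outcome is:

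\begin{thm}\label{thm mult}
Let $(E,K)$ satisfy \eqref{heeg}. Suppose that $p\ge5$, that $p\,\|\,N$, and that $\rb_{E,p}$ is surjective, which is automatic if $p=11$ or $p\ge17$. Then $\kappa^\infty\ne\{0\}$. Moreover, $\kappa\ne\{0\}$ if and only if $p\nmid\ord_\ell(\Delta_E)$ for every prime $\ell\mid N^+$ at which $E$ has split multiplicative reduction.
\end{thm}

\noindent Here $\Delta_E$ is the minimal discriminant, and $p$ may divide either $N^+$ or $N^-$.

Theorem \ref{thm mult} is a special case of a formula for the divisibility index
$$\sM_\infty=\inf\{n\ge0:\ c_{n+1}(m)\ne0\text{ for some }m\},$$
which holds for every reduction type.

\begin{thm}\label{thm E}
Let $(E,K)$ satisfy \eqref{heeg}, and let $p\ge5$ be any prime such that $\rb_{E,p}$ is surjective. Then
$$\sM_\infty=\ord_p\Bigl(c_E\prod_{\ell\mid N^+}c_\ell\Bigr).$$
In particular, Kolyvagin's conjecture holds for $(E,p,K)$.
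\end{thm}

\noindent The $c_\ell$ are the Tamagawa numbers of $E$. The integer $c_E$ is the Manin constant of the optimal curve isogenous to $E$, and it is prime to $p$ if $p^2\nmid N$. For $p\ge5$, Theorem \ref{thm E} is the refined Kolyvagin conjecture of W.~Zhang \cite[Conj.~4.5]{Z2} (see also \cite[\S1.1]{CS}). The version for newforms is Theorem \ref{thm main}. We do not treat $p\le3$ or small residual images.

The earlier results that we know of in arbitrary rank all restrict the reduction at $p$. Sweeting \cite{Sw} proved non-vanishing for $p\nmid 2ND$ under mild conditions. Burungale, Castella, Grossi and Skinner \cite{BCGS} proved non-vanishing, in many Eisenstein cases too, and the refined formula, when $p$ is good ordinary and split in $K$. For good ordinary $p\nmid D$, Castella and Sano \cite{CS} showed that the refined formula is equivalent to the anticyclotomic main conjecture. Good non-ordinary primes are studied by Kim \cite{Ki} and Lei--Zhao \cite{LZ}, and potentially ordinary primes by Lei--Neamti \cite{LN}. Jetchev \cite{Je} proved divisibility by a single Tamagawa number. The rank one applications in \cite{SZ} have been announced without hypotheses by OpenAI \cite{OA}. That work concerns Selmer corank at most one and is not used here.

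The proof follows Zhang's strategy of raising the level, with congruences modulo high powers of $p$ as in Sweeting's work. It has the following steps.
\begin{itemize}
\item We raise the level modulo $p^n$, with any level at $p$ and without multiplicity one (see \ref{functionals}). The resulting eigenvalues are lifted to newforms $g$ by Hensel's lemma in the Hecke algebra (see \ref{lifting}).
\item We show that $\sM_\infty$ is the least valuation of the toric periods of these newforms, and that they have the same local invariants as $E$, including the $p$-part of the Manin constant (see \ref{index} and \ref{auxiliary}).
\item Gross's formula and Kato's Euler system then give the lower bound for $\sM_\infty$ (see \S\ref{special}).
\item The upper bound needs the Birch--Swinnerton-Dyer formula in rank zero for $g$ and its twist. These forms may have any level at $p$ and no residually ramified Steinberg prime. We prove the formula using a second imaginary quadratic field, in which $p$ splits and the rank is one, and a second level-raising that returns to rank zero (see \S\ref{rank one} and \S\ref{rank zero}). This is why the behaviour of $p$ in $K$ plays no role.
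\end{itemize}
The last step uses a divisibility from the preprint \cite{FW} of Fouquet and Wan, stated in Theorem \ref{thm FW}. When $p\nmid ND$ only its weight two case is needed, for which see also \cite{CLW}.

\section{Notation and preliminary results}

\subsection{Coefficients and fields}
We fix $p\ge5$ and an isomorphism $\mathbb C\cong\overline\Q_p$. Let $F/\Q_p$ be a finite extension with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$. We write $\ord$ for the valuation with $\ord\varpi=1$, $\lg$ for length over $\OO$, and $\doteq$ for equality up to $\OO^\times$. For an $\OO$-module $U$ put $U_n=U/\varpi^nU$. The number of prime factors of $m$ is $\nu(m)$.

An imaginary quadratic field $K$ has discriminant $-D$, character $\chi_K$, and ring class fields $K[m]$. An \emph{eigenclass} is a cohomology class over $K$ on which $\Gal(K/\Q)$ acts by a sign.

\subsection{Newforms and Hypothesis (Im)}
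Unless we say otherwise, a newform $f=\sum a_i\sq^i$ has weight two, trivial character, level $N$, and coefficients in $\OO$. Let $\fo$ be the ring of integers of its Hecke field, and let $A/\Q$ be an associated abelian variety with an action of $\fo$. Modules over $\fo$ or $\fo\otimes\Z_p$ are tensored with $\OO$ over that ring. Put $T=\Ta_pA\otimes\OO$ and $W=T\otimes F/\OO$. Let $\rho$ and $\rb$ be the representations on $T$ and $T_1$, and let $\ad$ be the module of trace zero endomorphisms of $T$. The twists by $\chi_K$ are $f^K$ and $A^K$. We always assume:

\medskip\noindent\emph{Hypothesis} (Im). The image of $\rb$ contains a conjugate of $\GL_2(\F_p)$.\medskip

\noindent This hypothesis passes to quadratic twists and to congruent forms.

Let $H^1_f(K_v,T)$ be the Kummer image. It is all of the finite group $H^1(K_v,T)$ if $v\nmid p$. Its image $H^1_f(K_v,T_n)$ is its own annihilator under local duality, and is the preimage of $H^1_f(K_v,W)$. These conditions define the Selmer group
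$$\Sel(f/K)=\Sel(f)\oplus\Sel(f^K)\subset H^1(K,W),$$
where $\Sel(f)$ denotes the Selmer group over $\Q$.

\subsection{Tamagawa and Manin exponents}\label{tamagawa}
Let $\mathcal A$ be the N\'eron model of $A$, with component groups $\Phi_\ell$. Put
$$t_\ell(f)=\lg\bigl(\Phi_\ell(\F_\ell)\otimes\OO\bigr),\qquad h_\ell=\lg H^0(\Q_\ell,W),\qquad P_\ell=L_\ell(f,1)^{-1}.$$
Let $\omega_A$ generate the dual of $\Lie\mathcal A\otimes\OO$, and define $b(f)$ by $\log_{\omega_A}H^1_f(\Q_p,T)=\varpi^{b(f)}\OO$. The module $\mathcal A^0(\F_\ell)\otimes\OO$ has length $\ord(\ell P_\ell)$, and $\log_{\omega_A}$ maps the kernel of reduction at $p$ isomorphically to $p\OO$. Hence
\begin{equation}\label{volume}
h_\ell=t_\ell(f)+\ord P_\ell\quad(\ell\ne p),\qquad h_p=t_p(f)+\ord P_p+b(f).
\end{equation}

Let $\pi_f$ generate $\Hom(J_0(N),A)\otimes\OO$. As $\rb$ is irreducible, it induces a surjection $\Ta_pJ_0(N)\otimes_{\Z_p}\OO\to T$. With $\omega_f=f\,d\sq/\sq$, the \emph{Manin exponent} $e(f)\ge0$ is defined by $\pi_f^*\omega_A\doteq\varpi^{e(f)}\omega_f$.

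\begin{lem}\label{manin}
If $p^2\nmid N$, then $e(f)=0$. If $p\nmid(N,D)$, then $\omega_{A^K}\doteq\omega_A/\sqrt{-D}$.
\end{lem}

\begin{proof}
The first claim is proved as in \cite[\S4]{Ma}. We may choose $A$ so that $\pi_f$ comes from a map $J_0(N)\otimes\fo\to A$ with connected kernel. The reduction at $p$ is semistable, so by \cite[\S7.5, Thm.~4]{BLR} this map is surjective on the Lie algebras of the N\'eron models over $\Z_p$. Thus $\pi_f^*\omega_A$ is a primitive cotangent vector. So is $\omega_f$, by the $\sq$-expansion principle.

If $p\nmid(N,D)$, the N\'eron model at $p$ commutes with base change to $K$. The Weil restriction of $A_K$ is isogenous to $A\times A^K$ by an isogeny of $2$-power degree. So at $p$ the N\'eron model of $A^K$ has Lie algebra $\sqrt{-D}\Lie\mathcal A$.
\end{proof}

\subsection{Permissible pairs}
An odd prime $q\,\|\,N$ is \emph{neutral} for $f$ if $q\not\equiv0,\pm1\pmod p$, $a_q=-1$, and $\rb$ is unramified at $q$. Frobenius then has eigenvalues $-1$ and $-q$ on $T_1$. So $T_1$ has no cohomology over $\Q_q$ or over a ramified quadratic extension of $\Q_q$, and $t_q(f)=0$.

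The pair $(f,K)$ is \emph{permissible} if $N=N^+N^-$, where $N^-$ is a squarefree product of inert primes and each prime factor of $N^+$ is either split, or ramified and neutral. Ramified primes occur only in \S\ref{rank one} and \S\ref{rank zero}. The pair is \emph{indefinite} or \emph{definite} according as $\nu(N^-)$ is even or odd, that is, according as $L(f/K,s)$ has sign $-1$ or $+1$. Put
$$\Theta(f,K)=e(f)+\sum_{\ell\mid N^+}t_\ell(f).$$

\subsection{Kolyvagin primes and admissible primes}
Fix a permissible pair and a prime $r_0\nmid Np$ with $a_{r_0}\not\equiv r_0+1\pmod\varpi$. The primes defined here are assumed not to divide $2NDpr_0$. A prime $q$ is \emph{$n$-admissible of sign} $\eps_q=\pm1$ if $q\not\equiv\pm1\pmod p$ and $a_q\equiv\eps_q(q+1)\pmod{\varpi^n}$. We use three sets of squarefree integers:
\begin{itemize}
\item $\Lambda_n$, the products of inert primes $\ell$ with $a_\ell\equiv\ell+1\equiv0\pmod{\varpi^n}$;
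\item $\Lambda'_n$, the products of inert $n$-admissible primes;
\item $\Lambda''_n$, the products of split $n$-admissible primes of sign $-1$.
\end{itemize}

For a prime $\ell\in\Lambda_n$ we have $H^1(K_\ell,T_n)=H^1_\ur\oplus H^1_{\rm tr}$, where the transverse part $H^1_{\rm tr}$ consists of the classes that become trivial over $K[\ell]$. Both summands are isotropic, and each of their eigenspaces is free of rank one over $\OO_n$.

For an $n$-admissible $q$ we have $T_n=\OO_n\oplus\OO_n(1)$ over $\Q_{q^2}$. Accordingly $H^1(\Q_{q^2},T_n)=H^1_\ur\oplus H^1_{\rm ord}$. Both summands are isotropic, $\Gal(\Q_{q^2}/\Q_q)$ acts on them by $\eps_q$, and we identify each with $\OO_n$.

For $j\le n$, $m\in\Lambda_n$ and $Q\in\Lambda'_n$, let $\Sel_{m,Q}(T_j)\subset H^1(K,T_j)$ be defined by the conditions $H^1_{\rm tr}$ at $m$, $H^1_{\rm ord}$ at $Q$, and $H^1_f$ elsewhere. Each of these conditions for $T_1$ is the preimage of the one for $T_j$ under $T_1\hookrightarrow T_j$.

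\subsection{Choosing primes}
\begin{lem}\label{elements}
\begin{itemize}
\item[\rm(i)] The image of $\rho$ contains the scalars $\mu_{p-1}$.
\item[\rm(ii)] For each sign $\eps$, each coset of $G_K$ in $G_\Q$ contains an element with eigenvalues $\eps$ and $\eps a$ on $T$, for some $a\in\mu_{p-1}\setminus\{\pm1\}$.
\item[\rm(iii)] There is $\tau\in G_{\Q(\mu_{p^\infty})}$ with $T/(\tau-1)T\cong\OO$.
\end{itemize}
\end{lem}

\begin{proof}
By taking prime-to-$p$ parts of elements, it suffices to prove (i) and (ii) modulo $\varpi$. They follow at once from (Im), except for (ii) when $K\subset\Q(\rb)$. In that case $D=p\ge7$, and the coset is determined by whether $a$ is a square. There are both squares and non-squares other than $\pm1$.

For (iii), let $d\in\rho(G_\Q)$ be a lift of $\mathrm{diag}(a,1)$, $a\ne\pm1$, of order prime to $p$. Let $P$ be minimal among the closed subgroups of $\rho(G_\Q)\cap\SL_2(\OO)$ that are normalized by $d$ and reduce to the upper unipotent subgroup of $\SL_2(\F_p)$. It is a pro-$p$ group, and $d$ is diagonalizable on its Frattini quotient. By minimality $P$ has a single generator $x$, and $dxd^{-1}=x^{a'}$ with $a'\equiv a\pmod p$. An eigenvalue $u$ of $x$ therefore satisfies $u^{a'}=u^{\pm1}$, so $u=1$. Thus $x$ is unipotent and non-trivial modulo $\varpi$.
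\end{proof}

\begin{lem}\label{cheb}
There is $i_0\ge1$ such that the following hold for every $n$.
\begin{itemize}
\item[\rm(i)] Two non-zero eigenclasses in $H^1(K,T_1)$ are both non-zero at infinitely many primes in $\Lambda_n$.
\item[\rm(ii)] A non-zero eigenclass of sign $\eps$ in $H^1(K,T_1)$ is non-zero at infinitely many primes of sign $\eps$ in $\Lambda'_n$.
\item[\rm(iii)] There are infinitely many primes in $\Lambda''_n$. A class of order $\varpi^{i_0}$ in $H^1(\Q,\ad_{i_0})$ and a non-zero class in $H^1(\Q,\ad_1(1))$ are both non-zero at infinitely many of them.
\end{itemize}
\end{lem}

\begin{proof}
View eigenclasses as classes over $\Q$ in $T_1$ or $T_1\otimes\chi_K$. Let $G=\Gal(K(T)/\Q)$. The scalars of Lemma \ref{elements}(i) show that $H^1(G,-)$ vanishes on these two modules and on $\ad_1(1)$. As $f$ is not CM, the Lie algebra of $G$ is reductive and acts semisimply on $\ad\otimes F$ without invariants. So $H^1(G,\ad\otimes F)=0$. The modules $H^r(G,\ad)$ are finitely generated, so the exponent of $H^1(G,\ad_i)$ is bounded independently of $i$. Take $\varpi^{i_0}$ larger than this bound. Then each given class $c\in H^1(\Q,U)$ has non-zero restriction to $K(T)$.

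Let $\sigma$ be a complex conjugation in case (i), and the appropriate element of Lemma \ref{elements}(ii) otherwise. Then $U/(\sigma-1)U$ is cyclic, with the same exponent as $U$. Since $U_1$ is irreducible, the values of $c$ on $G_{K(T)}$ span a non-zero submodule of the form $\varpi^iU$. So
$$\tau\longmapsto c(\tau\sigma)=c(\tau)+c(\sigma)\in U/(\sigma-1)U$$
is a non-constant affine function on $G_{K(T)}$. Its zeros lie in one coset of a subgroup of index at least $5$. Choose $\tau$ outside two such cosets and apply the Chebotarev theorem to $\tau\sigma$.
\end{proof}

\subsection{Local conditions at the primes dividing $Np$}
Only finitely many inertial types at $p$ have conductor exponent at most $\ord_pN$. So there is a finite extension $F_0/\Q_p$, containing the completions of $K$ above $p$, over which every $J_0(N')$ with $\ord_pN'\le\ord_pN$ is semistable.

A class in $H^1(K_v,T_n)$ with $v\mid p$, or in $H^1(\Q_p,\ad_n)$, defines an extension of $\OO_n$, or of $T_n$, by $T_n$. Call the class \emph{semistable} if, over $F_0$, this extension is a subquotient of a lattice in a semistable representation with Hodge--Tate weights in $\{0,1\}$. It suffices to check this over an unramified extension of $F_0$, as one sees by inducing. At places not above $p$, call every class semistable.

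\begin{lem}\label{limit}
For each $j$ there is $n_0\ge j$ such that, for $n\ge n_0$ and $v\mid Np$, every semistable class in $H^1(K_v,T_n)$ or $H^1(\Q_v,\ad_n)$ reduces modulo $\varpi^j$ into the image of $H^1_f(K_v,T)$ or $H^1_f(\Q_v,\ad)$.
\end{lem}

\begin{proof}
The semistable classes form an inverse system of finite sets. So their images modulo $\varpi^j$ stabilize to the image of the inverse limit. For $v\nmid p$ we have $H^1_f=H^1$, and for $v\mid p$ we have $H^1_f=H^1_g$. For $\ad$ this holds because the local components of $f$ are generic. It remains to see that the inverse limit lies in $H^1_g$ when $v\mid p$. This follows from a theorem of T.~Liu \cite{Li}: a lattice is semistable if all its finite quotients are subquotients of semistable lattices with weights in a fixed interval.
\end{proof}

\section{Shimura curves and Heegner points}

\subsection{Hecke modules}
A \emph{level} is a pair $\bL=(L^+,L^-)$ of coprime positive integers with $L^-$ squarefree. It is indefinite if $\nu(L^-)$ is even, and definite otherwise. Let $X_\bL$ be the Shimura curve or Shimura set of an Eichler order of level $L^+$ in the quaternion algebra of discriminant $L^-$.

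Let $\TT_\bL$ be the $\OO$-algebra generated by the Hecke operators $\sT_r$, $r\nmid pL^+L^-$, on the $L^-$-new forms of level $L^+L^-$, localized at the maximal ideal $\fm$ attached to $\rb$. It is reduced, finite and flat over $\OO$. By \cite{Car} it carries a Galois representation $\rho_\bL$ of rank two, and deformations of $\rb$ are determined by their traces.

If $\bL$ is definite, put $M_\bL=\OO[X_\bL]_\fm$. Its natural pairing is perfect, since the stabilizers have order prime to $p$. If $\bL$ is indefinite, let $J_\bL$ be the Jacobian and put $H_\bL=(\Ta_pJ_\bL\otimes_{\Z_p}\OO)_\fm$. The Galois action factors through the matrix algebra of $\rho_\bL$, so $H_\bL=\rho_\bL\otimes_{\TT_\bL}M_\bL$ for a $\TT_\bL$-module $M_\bL$.

The operator $\eta=(\sT_{r_0}-r_0-1)/(a_{r_0}-r_0-1)$ is a unit at $\fm$ and takes divisors to divisors of degree zero. We write $\Kum(x)$ for the Kummer class of $\eta x$, with values in $H_\bL$.

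\subsection{Reduction of $X_\bL$}\label{reduction}
Let $\bL$ be indefinite and $r\,\|\,L^+L^-$. Let $\CX_r$ be the character group of the toric part of $J_\bL$ at $r$, tensored with $\OO$ and localized at $\fm$. Then $H_\bL$ has the quotient $\CX_r$, on which $\Frob_r^2=1$, and the toric submodule $\CX_r^\vee(1)$. The monodromy pairing gives a map $\CN:H_\bL\to\CX_r\to\CX_r^\vee(1)$, whose cokernel is the localized component group. If $r\ne p$, a generator of tame inertia acts by $1+\CN$. We use the following facts \cite[\S\S3--4]{Ri2}, \cite[\S5]{BD}.
\begin{itemize}
\item[(S1)] If $r\nmid L^+L^-$, the supersingular points of $X_\bL$ modulo $r$ are rational over $\F_{r^2}$ and form the set $X_{(L^+,L^-r)}$. The special fibre of $X_{(L^+r,L^-)}$ consists of two copies of that of $X_\bL$, crossing at these points. The degeneracy maps $(\alpha,\beta)$ restrict to $(1,\Fr)$ and $(\Fr,1)$ on the two copies.
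\item[(S2)] If $r\,\|\,L^+$, then $\CX_r=M_{(L^+/r,L^-r)}$ with its natural pairing, and $\Frob_r=-w_r$ on it, where $w_r$ is the Atkin--Lehner involution. In particular $\CN H_\bL=\CX_r^\vee(1)$.
\item[(S3)] If $r\mid L^-$, then $J_\bL$ has toric reduction, and $\CX_r$ is a saturated submodule of $M_{(L^+r,L^-/r)}$ with the induced pairing. The components of the special fibre form two copies of $X_{(L^+,L^-/r)}$. If $p\nmid r(r+1)$, the first copy identifies the localized component group with $M_{(L^+,L^-/r)}/(\sT_r^2-(r+1)^2)$.
\end{itemize}

We also use Ihara's lemma: for a prime $q\nmid pL^+L^-$, the map
\begin{equation}\label{ihara}
\alpha^*+\beta^*:H^1(X_{\bL,\overline\Q},\F)_\fm^{2}\longrightarrow H^1(X_{(L^+q,L^-),\overline\Q},\F)_\fm
\end{equation}
is injective. For $L^-=1$ see \cite{Ri1}. For $L^->1$ this is \cite[Thm.~1.1]{MS}, which asks only that the image of $\rb$ contain $\SL_2(\F_p)$ and imposes no condition at $p$. It is stated there for sufficiently small level. Our case follows because pullback to a smaller level has Eisenstein kernel.

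\subsection{Heegner points}\label{points}
Suppose the primes of $L^-$ are inert in $K$, and those of $L^+$ are split, or ramified and simple factors. For $m\in\Lambda_1$ there is a Heegner point $x(m)\in X_\bL$ of conductor $m$, and $\Gal(K[m]/K)$ acts on such points. For $\ell\mid m$ let $\sigma_\ell$ be the image in this group of a generator of $(\OO_K/\ell)^\times/\F_\ell^\times$. Put
$$y(m)=\sum_\tau\tau\prod_{\ell\mid m}\Bigl(\sum_{i=1}^{\ell}i\sigma_\ell^i\Bigr)x(m),$$
where $\tau$ runs over representatives for $\Gal(K[1]/K)$.

Let $\bL$ be indefinite and let $q\nmid m$ be inert, so that $q$ splits completely in $K[m]/K$. If $q\nmid L^-$, then $x(m)$ reduces to the point $x(m)$ of $X_{(L^+,L^-q)}$. If $q\mid L^-$, it reduces to a smooth point on the component $x(m)\in X_{(L^+,L^-/q)}$ of the first copy. Both statements hold up to the Galois action and Atkin--Lehner involutions; see \cite{BD}, \cite[\S3.7]{SZ}.

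\section{Kolyvagin's classes}\label{classes}

Let $(f,K)$ be indefinite, and let $\bL=(N^+,N^-Q)$ with $Q\in\Lambda'_n$ and $\nu(Q)$ even. Let $\pi:H_\bL\to T_n$ be Galois equivariant. For $m\in\Lambda_n$, the class $\pi\Kum(y(m))$ is the restriction of a unique class $c_\pi(m)\in H^1(K,T_n)$. These classes have the following properties.
\begin{itemize}
\item[(K1)] For $\ell\mid m$, the class $\loc_\ell c_\pi(m)$ is the image of $\loc_\ell c_\pi(m/\ell)$ under an isomorphism $H^1_\ur\to H^1_{\rm tr}$.
\item[(K2)] If $\pi$ is an eigenvector for the Atkin--Lehner involutions, then $c_\pi(m)$ is an eigenclass of sign $(-1)^{\nu(m)}\eps(\pi)$.
\end{itemize}
See \cite{Gr}, \cite[\S1.7]{Ho}, and for general $\pi$ \cite[\S5]{Sw}. The proofs use only the norm relation and the Eichler--Shimura congruence at $\ell$, and the action of complex conjugation on Heegner points. They do not involve the level at $p$.

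For $Q=1$ there is a surjection $H_\bL\to T$, unique up to a unit. Its reductions give Kolyvagin's classes $c_n(m)$, and we put
$$\sM_\infty(f,K)=\inf\{n\ge0:\ c_{n+1}(m)\ne0\text{ for some }m\in\Lambda_{n+1}\}.$$

\begin{lem}\label{kummer}
We have $c_n(m)\in\Sel_{m,1}(T_n)$.
\end{lem}

\begin{proof}
We follow \cite[Prop.~6.2]{Gr}. Places dividing $N^-$ split completely in $K[m]$, so there is nothing to prove there. At any other $v\nmid m$, the image of $c_n(m)$ in $H^1(K_v,A)\otimes\OO$ is represented by an unramified cocycle with values in the span of the Heegner points. By Lang's theorem it vanishes if these points lie in $\mathcal A^0$. This is clear for $v\nmid N$.

Let $v$ lie over $\ell\mid N^+$. The Heegner points and their translates by $\sT_{r_0}$ are ordinary at $v$, and their level structures at $\ell$ are either all \'etale or all multiplicative. So they reduce to the smooth locus of one component of the special fibre. A divisor of degree zero supported there lies in the identity component of the N\'eron model.
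\end{proof}

\section{Level-raising modulo $\varpi^n$}

\subsection{Eigenfunctionals}\label{functionals}
Let $\CF_n(\bL)$ be the module of linear maps $\phi:M_\bL\to\OO_n$ with $\phi\sT_r=a_r\phi$ for almost all $r$. By the Chebotarev theorem this identity then holds for all $r\nmid pNL^+L^-$. If $\bL$ is indefinite, the Eichler--Shimura relation and \cite{Car} identify $\CF_n(\bL)$ with $\Hom_{\OO[G_\Q]}(H_\bL,T_n)$. The surjective maps are the elements of order $\varpi^n$.

The next lemma is a form of the reciprocity laws of Bertolini and Darmon \cite{BD}; compare \cite[\S5]{Sw}.

\begin{lem}\label{change}
Let $q\nmid L^+L^-$ be $n$-admissible of sign $\eps$.
\begin{itemize}
\item[\rm(a)] If $\bL$ is indefinite, then $\pi\mapsto\pi(\alpha_*-\eps\beta_*)$ is an isomorphism from $\CF_n(\bL)$ to $\CF_n(L^+q,L^-)^{w_q=-\eps}$.
\item[\rm(b)] If $\bL$ is indefinite, there is an isomorphism $\CF_n(\bL)\to\CF_n(L^+,L^-q)$, $\pi\mapsto\phi$, given on supersingular points by $\phi(x)=\pi\Kum(x)\in H^1_\ur$.
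\item[\rm(c)] If $\bL$ is definite, there is an isomorphism $\CF_n(\bL)\to\CF_n(L^+,L^-q)$, $\phi\mapsto\pi$. If a $\Q_{q^2}$-point $x$ reduces to a smooth point on the component $\bar x$ of the first copy, then $\pi\Kum(x)=\phi(\bar x)\in H^1_{\rm ord}$.
\end{itemize}
These maps commute with degeneracy maps and Atkin--Lehner involutions at the primes of $L^+$.
\end{lem}

\begin{proof}
(a) Put $H'=H_{(L^+q,L^-)}$. By \eqref{ihara}, the map $(\alpha_*,\beta_*):H'\to H_\bL^2$ is surjective. Its kernel $H''$ contains $\CX_q^\vee(1)$, and $H''/\CX_q^\vee(1)$ embeds in $\CX_q$. Let $\pi':H'\to T_n$ be equivariant. As $T_n$ is unramified at $q$, the map $\pi'$ kills $\CN H'=\CX_q^\vee(1)$. So $\Frob_q^2=1$ on $\pi'(H'')$. Every non-zero Galois submodule of $T_n$ contains $T_1$, on which $\Frob_q^2\ne1$. Hence $\pi'(H'')=0$, and $\pi'=\pi_1\alpha_*+\pi_2\beta_*$ for unique $\pi_1,\pi_2$. The claim follows because $w_q$ exchanges $\alpha$ and $\beta$.

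(b) We first show that the supersingular divisors generate
$$(J_\bL(\F_{q^2})\otimes\OO)_\fm=H_\bL/(\Frob_q^2-1)H_\bL.$$
If not, class field theory gives an $\F$-torsor $Y$ on $X_\bL$ over $\F_{q^2}$ in which all supersingular points split, and whose geometric class $c$ is non-zero and killed by $\fm$. Compare $\alpha^*Y$ with $\beta^*\Fr^*Y$ on the special fibre in (S1). They are equal on the second copy. On the first copy they are identified by the $q^2$-Frobenius of $Y$, which is the identity above the crossing points. So the identifications glue, and $\alpha^*c=\beta^*\Fr^*c$. This contradicts \eqref{ihara}.

A non-zero $\pi$ has image $\varpi^iT_n\ne0$, which has non-zero image in $T_n/(\Frob_q^2-1)T_n$. Hence $\pi\mapsto\phi$ is injective.

Next, a Frobenius lift splits $H'$ into two copies of $M_{(L^+q,L^-)}$, with residual eigenvalues $\eps$ and $\eps q$. The second maps to zero in $\CX_q$. So by (S2), $M_{(L^+,L^-q)}$ is a quotient of $M_{(L^+q,L^-)}$ on which $w_q=-\eps$. Together with (a), this gives $\#\CF_n(L^+,L^-q)\le\#\CF_n(\bL)$, so our injection is bijective.

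(c) Now put $H'=H_{(L^+,L^-q)}$. The toric submodule is the summand with residual eigenvalue $\eps q$, so it is a copy of $M_{(L^+,L^-q)}$. Every equivariant map $H'\to T_n$ kills $\CN H'$. Hence $\CF_n(L^+,L^-q)$ is the module of eigenfunctionals on the component group. By (S3) this is $\CF_n(\bL)$, since $a_q^2\equiv(q+1)^2\pmod{\varpi^n}$.

By the rigid uniformization of the Jacobian, $\Kum(x)$ comes from the toric submodule, and its restriction to inertia is the class of $\eta x$ in the component group. This gives the formula. The last assertion of the lemma holds because all the constructions are natural.
\end{proof}

\begin{cor}\label{unique}
Let $(N^+,N^-)$ be any indefinite level with product $N$. There is a constant $C$, depending only on $f$, such that the following holds for $n>C$ and every squarefree product $Q$ of $n$-admissible primes. The module $\CF_n(N^+,N^-Q)$ contains a surjection, and any two surjections agree modulo $\varpi^{n-C}$ up to a unit.
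\end{cor}

\begin{proof}
As $f$ is new, the largest quotient of $M_{(N^+,N^-)}$ on which each $\sT_r$ acts by $a_r$ is the sum of $\OO$ and a finite module. Let $\varpi^C$ kill the latter. Then $\CF_n(N^+,N^-)$ is the sum of $\OO_n$ and a module killed by $\varpi^C$. By Lemma \ref{change}, so is $\CF_n(N^+,N^-Q)$.
\end{proof}

\subsection{Lifting to newforms}\label{lifting}
The choice of primes in the next proof follows the method of Ramakrishna, in the relative form of Fakhruddin, Khare and Patrikis \cite{FKP}; see also \cite{Sw}. We need no modularity lifting theorem.

\begin{prop}\label{lift}
Let $(f,K)$ be permissible and let $s,n'\ge1$. If $n$ is large, then for every $Q\in\Lambda'_n$ with $\nu(Q)\le s$ there are $S\in\Lambda''_n$, $S>1$, and a newform $g$ of level $NQS$ whose Galois representation is congruent to $T$ modulo $\varpi^{n'}$.
\end{prop}

\begin{proof}
\emph{Step 1: the adjoint Selmer group.} At an $n$-admissible prime $q$ we have $\ad_i=\OO_i(1)\oplus\OO_i\oplus\OO_i(-1)$ for $i\le n$. So $H^1(\Q_q,\ad_i)$ is the sum of the unramified line and the ordinary line $H^1(\Q_q,\OO_i(1))$. For a product $R$ of such primes, define $\Sel_R(\ad_i)$ by the ordinary lines at $R$ and by the images of $H^1_f(\Q_v,\ad)$ elsewhere.

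In the Greenberg--Wiles formula, $p$ contributes $i$, the real place contributes $-i$, and the other places contribute $0$. So this group and its dual Selmer group have the same length. For $i\le i_0$ they are the $\varpi^i$-torsion in the corresponding groups for $i_0$. Hence $\Sel_R(\ad_{i_0})$ is isomorphic to its dual Selmer group.

Start with $R=Qq'$ for any prime $q'\in\Lambda''_n$. Suppose that $\Sel_R(\ad_{i_0})$ contains a class $c$ of order $\varpi^{i_0}$. Then the dual group contains such a class $c^*$. By Lemma \ref{cheb}(iii) there is a new prime $q\in\Lambda''_n$ at which $c\ne0$ and $c^*$ generates the unramified line. By global reciprocity with $c^*$, every class in $\Sel_{Rq}(\ad_{i_0})$ is unramified at $q$, hence zero at $q$. So $\Sel_{Rq}(\ad_{i_0})\subsetneq\Sel_R(\ad_{i_0})$. Repeating this, we reach $R=QS$ with
\begin{equation}\label{small}
\varpi^{i_0-1}\Sel_R(\ad_{i_0})=0,\qquad\dim\Sel_R(\ad_1)\le\dim\Sel_1(\ad_1)+s+1.
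\end{equation}

\emph{Step 2: the cotangent module.} Let $\TT=\TT_{(N,R)}$. Corollary \ref{unique} for the level $(N,1)$ shows that $\sT_r\mapsto a_r$ defines a homomorphism $\psi:\TT\to\OO_n$. Put $\Omega=\Omega_{\TT/\OO}\otimes_\psi\OO_n$. As $\TT$ is generated by traces, $\Hom(\Omega,\OO_i)$ injects into $H^1(\Q,\ad_i)$ for $i\le n$.

The resulting classes are unramified outside $NRp$ and semistable at $p$. They are ordinary at $q\mid R$, because the trace of a Frobenius lift is the constant $\eps_q(q+1)$ in $\TT$. Take $n_0$ from Lemma \ref{limit} for $j=i_0$. A surjection $\Omega\to\OO_{n_0}$ would give a class of order $\varpi^{i_0}$ in $\Sel_R(\ad_{i_0})$, contrary to \eqref{small}. So $\varpi^{n_0}\Omega=0$. Also
$$\dim\Omega/\varpi\Omega\le\dim\Sel_R(\ad_1)+\sum_{v\mid Np}\dim H^1(\Q_v,\ad_1).$$
Hence $\lg\Omega\le C'$ for a constant $C'$ that depends only on $f$, $K$ and $s$.

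\emph{Step 3: Hensel's lemma.} Let $n>2C'$. Write $\TT=\OO[X_1,\dots,X_d]/I$, and lift $\psi$ to a point $x\in\OO^d$. There are $F_1,\dots,F_d\in I$ whose Jacobian determinant at $x$ has valuation at most $C'$. They vanish at $x$ modulo $\varpi^n$, so they have a common zero $x^*\equiv x\pmod{\varpi^{n-C'}}$ in $\OO^d$.

Write $F_i=\sum_lF_{il}(X_l-x_l^*)$ and let $u\in\TT$ be the image of $\det(F_{il})$. Then $u$ kills every $X_l-x_l^*$. Moreover $u\ne0$, since $\psi(u)$ is congruent to the Jacobian determinant modulo $\varpi^{n-C'}$. As $\TT$ is flat, $u\TT=u\OO$ is free of rank one, and $\TT$ acts on it through $x^*$.

We obtain a newform $g$ of level $N'R$, with $N'\mid N$, that is congruent to $f$ modulo $\varpi^{n-C'}$. For $q\mid R$ the eigenvalues of $\rb(\Frob_q)$ force $a_q(g)=\eps_q$. So by Lemma \ref{change}(a), $\CF_{n-C'}(N',1)$ contains a surjection. For large $n$ this forces $N'=N$.
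\end{proof}

\section{Congruences of Heegner points}

In this section $(f,K)$ is indefinite and $\sM_\infty=\sM_\infty(f,K)$. We fix $j\ge1$ and take $n$ large in terms of $f$, $K$ and $j$.

\subsection{The classes $c(m,Q)$ and the periods $\lambda(m,Q)$}
For each $Q\in\Lambda'_n$ choose a surjection in $\CF_n(N^+,N^-Q)$, and let $m\in\Lambda_n$. If $\nu(Q)$ is even, \S\ref{classes} gives a class whose reduction we call $c(m,Q)\in H^1(K,T_j)$. If $\nu(Q)$ is odd, we evaluate the surjection at $y(m)$ and reduce, obtaining $\lambda(m,Q)\in\OO_j$. These are the elements considered in \cite{Sw}.

By Corollary \ref{unique}, the surjection is unique modulo $\varpi^j$ up to a unit. So it is an Atkin--Lehner eigenvector modulo $\varpi^j$, the elements are well defined up to units, and $c(m,1)\doteq c_j(m)$.

\begin{prop}\label{reciprocity}
If $\nu(Q)$ is even, then $c(m,Q)\in\Sel_{m,Q}(T_j)$, and for each prime $q\in\Lambda'_n$,
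$$\loc_qc(m,Q)\doteq\begin{cases}\lambda(m,Qq)\in H^1_\ur&\text{if }q\nmid Q,\\ \lambda(m,Q/q)\in H^1_{\rm ord}&\text{if }q\mid Q.\end{cases}$$
\end{prop}

\begin{proof}
The formulas follow from Lemma \ref{change}, Corollary \ref{unique} and \ref{points}. The condition at $m$ is (K1). At any other place $v$, the class modulo $\varpi^n$ becomes the image of a Kummer class over an unramified extension. So it is unramified if $v\nmid NQp$. If $v\mid p$ it is semistable, because the Jacobian is isogenous to a factor of $J_0(NQ)$. Lemma \ref{limit} now gives the conditions at $v\mid Np$.
\end{proof}

\subsection{The index in terms of periods}\label{index}
Suppose that a system of classes as above vanishes modulo $\varpi^i$ and is defined modulo $\varpi^{i+1}$. Dividing by $\varpi^i$ gives \emph{residual classes} $\bar c(m,Q)\in\Sel_{m,Q}(T_1)$, which again satisfy (K1) and (K2). The following argument goes back to Kolyvagin; compare \cite[Prop.~5.2]{Mc}, \cite{Z1} and \cite{Sw}.

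\begin{lem}\label{move}
Suppose $\bar c(m,Q)\ne0$, and let $r$ be a prime factor of $mQ$. There is $m'\in\Lambda_n$, prime to $m$ and with $\nu(m')\le2$, such that $\loc_r\bar c(mm',Q)\ne0$.
\end{lem}

\begin{proof}
Choose a sign $\eps$ with $H^1(K_r,T_1)^\eps\ne0$. If necessary, multiply $m$ by a prime in $\Lambda_n$ at which $\bar c(m,Q)$ is non-zero. By (K1) and (K2) we may thus assume that $\bar c(m,Q)$ is non-zero of sign $-\eps$.

By Poitou--Tate duality, the classes satisfying the conditions of $\Sel_{m,Q}(T_1)$ away from $r$ have maximal isotropic image in $H^1(K_r,T_1)$. So they include a non-zero class $d$ of sign $\eps$. By Lemma \ref{cheb}(i), choose a new prime $\ell\in\Lambda_n$ at which $d$ and $\bar c(m,Q)$ are both non-zero. At $\ell$, the classes $d$ and $\bar c(m\ell,Q)$ span the unramified and transverse lines of sign $\eps$, so their local pairing is non-zero. It vanishes at all places other than $\ell$ and $r$. By global reciprocity it is non-zero at $r$.
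\end{proof}

\begin{prop}\label{periods}
\begin{itemize}
\item[\rm(i)] Every $\lambda(1,Q)$ is divisible by $\varpi^{\min(j,\sM_\infty)}$.
\item[\rm(ii)] If $\sM_\infty<j$, there is $s$, independent of $n$, such that $\ord\lambda(1,Q)=\sM_\infty$ for some $Q\in\Lambda'_n$ with $\nu(Q)$ odd and at most $s$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Let $i\le j$ be maximal such that all $c(m,Q)$ and $\lambda(m,Q)$ vanish modulo $\varpi^i$. Suppose $i<j$, and take a non-zero residual element with $\nu(Q)$ minimal. Suppose that $Q$ has a prime factor $q$. If $\nu(Q)$ is odd, Proposition \ref{reciprocity} gives $\bar c(m,Q/q)\ne0$. If $\nu(Q)$ is even, Lemma \ref{move} with $r=q$ gives $\bar\lambda(mm',Q/q)\ne0$. Both contradict minimality. So $Q=1$, and $\sM_\infty\le i$.

(ii) By the proof of (i), the residual elements are defined for $i=\sM_\infty$. Fix $m_0\in\Lambda_{i+1}$ with $c_{i+1}(m_0)\ne0$. By Lemma \ref{kummer}, Lemma \ref{move} applies to the system $c_{i+1}(m)$, $m\in\Lambda_{i+1}$. Together with (K1), it lets us replace each prime of $m_0$ by at most two primes in $\Lambda_n$. So $\bar c(m,1)\ne0$ for some $m\in\Lambda_n$ with $\nu(m)\le2\nu(m_0)$.

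We now trade the primes of $m$ for admissible primes. Suppose $\bar c(m,Q)\ne0$ and $\ell\mid m$. By Lemma \ref{cheb}(ii), choose $q_1$ at which this class is non-zero. Then $\bar\lambda(m,Qq_1)\ne0$. As above, there is a non-zero eigenclass $d$ satisfying the conditions of $\Sel_{m,Qq_1}(T_1)$ away from $\ell$. Choose $q_2$ at which $d$ is non-zero.

By Proposition \ref{reciprocity}, $d$ and $\bar c(m,Qq_1q_2)$ pair non-trivially at $q_2$, hence also at $\ell$. By (K1), $\bar c(m/\ell,Qq_1q_2)\ne0$. Repeating this gives $\bar c(1,Q)\ne0$ with $\nu(Q)\le4\nu(m_0)$. One more prime gives $\bar\lambda(1,Qq)\ne0$.
\end{proof}

\subsection{The auxiliary newforms}\label{auxiliary}
For a definite pair $(g,K)$ of level $\bL$, let $\phi_g:M_\bL\to\OO$ be a surjection with the eigenvalues of $g$, and put $\lambda(g,K)=\phi_g(y(1))$. For any newform $f$, identify $T$ with $H_1(A(\mathbb C),\Z)\otimes\OO$. Let $\Omega_A^\pm$ be the periods of $\omega_A$ on generators of the eigenspaces $T^\pm$ of complex conjugation, and put $\Omega_f^\pm=\varpi^{-e(f)}\Omega_A^\pm$.

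\begin{thm}\label{compare}
Fix $s$ as well as $j$. If $n$ is large, then for every $Q\in\Lambda'_n$ with $\nu(Q)\le s$ there are $S\in\Lambda''_n$, $S>1$, and a newform $g$ of level $NQS$ with the following properties. The pair $(g,K)$ is permissible, $a_q(g)=\eps_q$ for $q\mid QS$, and
\begin{itemize}
\item[\rm(i)] $\Sel(g/K)[\varpi^j]=\Sel_{1,Q}(T_j)$;
\item[\rm(ii)] $\Theta(g,K)=\Theta(f,K)$;
\item[\rm(iii)] if $\nu(Q)$ is odd, then $\lambda(g,K)\doteq\lambda(1,Q)$ in $\OO_j$;
\item[\rm(iv)] if all primes of $Q$ have sign $-1$, then $L(g,1)/\Omega_g^+\doteq L(f,1)/\Omega_f^+$ in $\OO_j$.
\end{itemize}
\end{thm}

\begin{proof}
Take $g$ from Proposition \ref{lift}, with $n'$ large in terms of $f$, $K$ and $j$. The signs at $QS$ and at the neutral primes of $f$ are determined by $\rb$.

(i) At $v\mid Np$, Lemma \ref{limit} shows that the Kummer condition for $g$ modulo $\varpi^j$ is contained in that for $f$. At $q\mid Q$ it is contained in $H^1_{\rm ord}$, by rigid uniformization. These inclusions are equalities because all the conditions are self-dual. At $S$ there is no local cohomology.

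(iii) We have $\phi_gw_q=\phi_g$ for $q\mid S$. Transport $\phi_g$ modulo $\varpi^{n'}$ to the level $(N^+S,N^-)$ by Lemma \ref{change}(b),(c), apply Lemma \ref{change}(a), and transport back. This gives
$$\phi_g\equiv\phi\prod_{q\mid S}(\alpha_*+\beta_*)\pmod{\varpi^{n'}}$$
for a surjection $\phi\in\CF_{n'}(N^+,N^-Q)$. At a split prime both degeneracy maps send $y(1)$ to $y(1)$. So $\lambda(g,K)\equiv2^{\nu(S)}\phi(y(1))$, and Corollary \ref{unique} applies.

(iv) On the modular curve, Lemma \ref{change}(a) and Corollary \ref{unique} give
\begin{equation}\label{param}
\pi_g\doteq\pi_f\prod_{q\mid QS}(\alpha_*-\eps_q\beta_*)\pmod{\varpi^{n'-C}}.
\end{equation}
The path $\eta\{0,\infty\}$ is closed, and its image under $\pi_f$ is $L(f,1)/\Omega_f^+$ times a generator of $T^+$. The same holds for $g$. Both degeneracy maps fix $\{0,\infty\}$, and $1-\eps_q=2$ is a unit. This proves (iv).

(ii) The degeneracy maps in \eqref{param} commute with the Hecke operators at $\ell\mid Np$. So $a_\ell(g)\equiv a_\ell\pmod{\varpi^{n'-C}}$ for these $\ell$. As $P_\ell\ne0$ and $h_\ell$ is finite, $\ord P_\ell$ and $h_\ell$ are the same for $f$ and $g$. By \eqref{volume}, so is $t_\ell$ for $\ell\mid N$, $\ell\ne p$. The primes of $S$ are neutral for $g$. If $p\nmid N^+$, we are done by Lemma \ref{manin}.

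Otherwise we must compare $t_p+e$, or equivalently, by \eqref{volume}, $b-e$. Let $z_u$ be the point near the cusp $\infty$ with Tate parameter $u$, and put $x=(z_p)-(\infty)\in J_0(NQS)(\Q_p)$. Its image in $J_0(N)$ under the product in \eqref{param} is $x'=\sum_{d\mid QS}\pm((z_{p^d})-(\infty))$. Since
$$\log_{\omega_g}\bigl((z_u)-(\infty)\bigr)=\sum_ia_i(g)u^i/i,$$
and similarly for $f$, both $\log_{\omega_g}x$ and $\log_{\omega_f}x'$ lie in $p\OO^\times$. So, modulo torsion, the Kummer class of $\pi_fx'$ is exactly divisible by $\varpi^{\ord p-b(f)+e(f)}$, and likewise for $\pi_gx$.

By \eqref{param} the two classes agree up to a unit in $H^1(\Q_p,T_{n'-C})$. The torsion of the local $H^1$ has the same length $h_p$ for both forms. So for large $n'$, the order of this common class determines both exponents, and they are equal.
\end{proof}

\section{Special value formulas}\label{special}

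If $L(f,1)\ne0$, then $\Sel(f)$ is finite \cite[Thm.~14.2]{Ka}, and we define
$$\Delta(f)=\ord\frac{L(f,1)}{\Omega_A^+}-\lg\Sel(f)-\sum_\ell t_\ell(f).$$
The Birch--Swinnerton-Dyer formula predicts that $\Delta(f)=0$.

\subsection{Kato's inequality}
\begin{prop}\label{kato}
If $L(f,1)\ne0$, then $\Delta(f)\ge0$.
\end{prop}

\begin{proof}
Let $H^i=H^i(\Z[1/p],T)$ be as in \cite[\S8.2]{Ka}, and let $\mathbf H^i$ be the corresponding Iwasawa cohomology over the cyclotomic $\Z_p$-extension. Let $\mathbf z\in\mathbf H^1$ be Kato's element attached to a generator of the Betti lattice, and let $z\in H^1$ be its image.

By \cite[Thm.~12.5(3),(4)]{Ka}, the characteristic ideal of $\mathbf H^2$ divides that of $\mathbf H^1/\mathbf z$, provided that the local $\mathbf H^2$ at $p$ is finite. The large image hypothesis there is needed only through the irreducibility of $\rb$ and Lemma \ref{elements}(iii); see \cite[\S2.5]{Sk}. The local $\mathbf H^2$ is finite if the reduction is potentially good. Otherwise the only stable line in $T\otimes F$ at $p$ is a twist of $F(1)$ by a character of order at most two. As $p\ge5$, this line stays non-trivial over the $\Z_p$-extension, so by local duality the local $\mathbf H^2$ is again finite. Descent as in \cite[\S14.14]{Ka} now gives $\lg H^2\le\lg(H^1/\OO z)$.

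Put $H^1_s=H^1(\Q_p,T)/H^1_f$. By the explicit reciprocity law \cite[Thm.~12.5(1)]{Ka},
$$\lg(H^1_s/\OO z)=\ord\bigl(P_pL(f,1)/\Omega_A^+\bigr)+b(f).$$
Let $\Sel'\supset\Sel(f)$ be defined by the unramified conditions away from $p$. Poitou--Tate duality gives $\lg\Sel'=\lg\Sel(f)+\sum_{\ell\ne p}t_\ell(f)$, and an exact sequence
$$0\to H^1\to H^1_s\to(\Sel')^\vee\to H^2\to H^2(\Q_p,T)\to0.$$
The last term has length $h_p$. Hence $\lg\Sel'\le\lg(H^1_s/\OO z)-h_p$, and \eqref{volume} completes the proof.
\end{proof}

\subsection{The Ribet--Takahashi formula}
Let $(f,K)$ be definite, and for $d\mid N^-$ let $\bL=(N/d,d)$. If $\nu(d)$ is even, let $\pi:H_\bL\to T$ be a surjection with adjoint $\pi^\vee$, and put $\delta(d)=\ord(\pi\pi^\vee)$. If $\nu(d)$ is odd, put $\delta(d)=\ord\langle x,x\rangle$ for a primitive $f$-eigenvector $x\in M_\bL$. For $r\mid N^-$ put $\bar t_r=t_r(f)+t_r(f^K)$. This is the length of $\Phi_r(\overline\F_r)\otimes\OO$. The next proof follows \cite{RT}.

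\begin{lem}\label{RT}
If $N^-$ has a prime factor $q\not\equiv0,\pm1\pmod p$, then $\delta(1)=\delta(N^-)+\sum_{r\mid N^-}\bar t_r$.
\end{lem}

\begin{proof}
Let $\nu(d)$ be even and $r\mid N^-$. Let $T^{\rm tor}\subset T$ be the toric line at $r$, so that $\CN T=\varpi^{\bar t_r}T^{\rm tor}$. Define $i_r(d)$ by $\pi(\CX_r^\vee(1))=\varpi^{i_r(d)}T^{\rm tor}$. Dually, $\pi^\vee$ sends a generator of $T/T^{\rm tor}$ to $\varpi^{i_r(d)}$ times a primitive eigenvector in $\CX_r$. Computing the monodromy pairing of this image with itself in two ways, and using (S2) and (S3), we get
$$\delta(d)+\bar t_r=2i_r(d)+\begin{cases}\delta(dr)&\text{if }r\nmid d,\\ \delta(d/r)&\text{if }r\mid d.\end{cases}$$
If $r\nmid d$, then $\CX_r^\vee(1)=\CN H_\bL$. So $i_r(d)=\bar t_r$ and $\delta(d)=\delta(dr)+\bar t_r$. For distinct primes $r,r'\mid d$ it follows that
$$\delta(d/rr')=\delta(d)+\bar t_r+\bar t_{r'}-2i_r(d).$$
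By symmetry, $i_r(d)$ is the same for all $r\mid d$. It is zero if $q\mid d$, because the toric submodules at $q$ are the images of $\Frob_q^2-1$. Now add the primes of $N^-$ one at a time, starting with $q$.
\end{proof}

\subsection{Gross's formula}
\begin{prop}\label{gross}
Let $(f,K)$ be as in Lemma \ref{RT}. Then $\lambda(f,K)\ne0$ if and only if $L(f/K,1)\ne0$, and in that case
$$2\ord\lambda(f,K)=2\Theta(f,K)+\lg\Sel(f/K)+\Delta(f)+\Delta(f^K).$$
\end{prop}

\begin{proof}
We use Gross's formula in the form of \cite[Thm.~1.2]{CST}, which allows ramified primes that exactly divide $N$. Up to a unit it reads
$$\sqrt{-D}\,L(f/K,1)\doteq\varpi^{-\delta(N^-)}\lambda(f,K)^2\int_{X_0(N)(\mathbb C)}\omega_f\wedge\bar\omega_f.$$
By the bilinear relations, the integral is a unit multiple of $\varpi^{\delta(1)}\Omega_f^+\Omega_f^-$. By Lemma \ref{manin}, $\Omega^+_{A^K}\doteq\Omega_A^-/\sqrt{-D}$. So Lemma \ref{RT} gives
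$$\ord\frac{L(f,1)L(f^K,1)}{\Omega_A^+\Omega_{A^K}^+}=2\ord\lambda(f,K)+\sum_{r\mid N^-}\bar t_r-2e(f).$$
Finally, $t_\ell(f^K)=t_\ell(f)$ if $\ell$ splits. Both vanish if $\ell\mid D$, since $\ell$ is then good or neutral for $f$.
\end{proof}

\section{The rank one case}\label{rank one}

In this section $f$ has a neutral prime $q_0$ that ramifies in $K$, and all primes dividing $2pN/q_0$ split in $K$. So $(f,K)$ is permissible with $N^-=1$. Write $p=v\bar v$, with $v$ induced by our isomorphism $\mathbb C\cong\overline\Q_p$. Let $\Sigma$ be the set of primes dividing $pN/q_0$, and put $y_K=\pi_f\Kum(y(1))\in H^1_f(K,T)$. Let $K_\infty/K$ be the anticyclotomic $\Z_p$-extension, with group $\Gamma$, and let $\OO^\ur$ be the completed maximal unramified extension of $\OO$.

\subsection{The logarithm of the Heegner point}
Put $N'=q_0\prod_{\ell\in\Sigma,\,\ell\ne p}\ell^{\ord_\ell N+2}$. Choose an ideal $\fN$ of $\OO_K$ with $\OO_K/\fN\cong\Z/N'$. For a $p$-adic modular function $G$ of tame level $N'$, let $G[\fN]$ be the sum of its values at the Heegner points of conductor one attached to $\fN$.

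The next formula is due to Bertolini, Darmon and Prasanna \cite{BDP} for $p\nmid N$; see \cite{LZZ} for general level. The short argument below is also found in \cite[\S4.5]{BT}.

\begin{lem}\label{log}
For $G_f=\sum_{(i,\Sigma)=1}a_i\sq^i/i$ we have $G_f[\fN]=\pm\prod_{\ell\in\Sigma}P_\ell\cdot\log_{\omega_f}y_K$.
\end{lem}

\begin{proof}
Let $\mathcal Y$ be the component of the ordinary locus of $X_0(N)$ that contains $\infty$. It has smooth reduction, so $G_0(x)=\log_{\omega_f}((x)-(\infty))$ is analytic on each of its residue discs. Let $\Fr$ be the canonical lift of Frobenius, and put $UG(x)=\sum_{\Fr x'=x}G(x')$. Let $u=1$ if $p\nmid N$, and $u=0$ otherwise. The Hecke relation at $p$ reads $UG_0+uG_0\circ\Fr=a_pG_0$. So $U$ kills
$$G_1=G_0-\frac{a_p}pG_0\circ\Fr+\frac upG_0\circ\Fr^2.$$
The function $\sum_{p\nmid i}a_i\sq^i/i$ on $\mathcal Y$ has the same differential as $G_1$ and is also killed by $U$. Their difference is constant on residue discs. Each fibre of $\Fr$ lies in a single disc, so the difference is zero.

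With the level structure at $p$ defined by $v$, the Heegner points lie in $\mathcal Y$ and are permuted by $\Fr$. Summing over them gives $\pm P_p\log_{\omega_f}y_K$. Removing the terms with $\ell\mid i$, for $\ell\in\Sigma$ and $\ell\ne p$, replaces $G(\sq)$ by $G(\sq)-a_\ell\ell^{-1}G(\sq^\ell)$. This multiplies the sum by $P_\ell$.
\end{proof}

\subsection{An anticyclotomic divisibility}
Let $\varphi$ be a newform of even weight $k$ and trivial character, with any coefficients. Call it \emph{related to $f$} if its level divides $N$, is divisible by $q_0$ and is prime to $p$, and if its self-dual Galois representation $T_\varphi$ reduces to $\rb$. Then $a_{q_0}(\varphi)=-q_0^{k/2-1}$.

The construction of \cite{BDP}, \cite{Hs}, \cite[\S3]{CH} attaches to every integral $p$-adic cusp form $\sum b_i\sq^i$ of weight $k$ and tame level $N'$ an integral measure $\sL_\fN$ on $\Gamma$. The measure is linear in the form, and its total mass is $(\sum_{p\nmid i}b_ii^{-k/2}\sq^i)[\fN]$. For a newform $\varphi$, it is the square root of the anticyclotomic $p$-adic $L$-function of $T_\varphi$, and it is independent of $\fN$ up to a unit.

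Let $X(\varphi)$ be the Pontryagin dual of the group of classes in $H^1(K_\infty,T_\varphi\otimes\Q_p/\Z_p)$ that are locally trivial at all places not above $\bar v$. We use the conventions of \cite{Cas} for the action of $\Gamma$, and enlarge $\OO$ to contain the coefficients of $\varphi$.

\begin{thm}[Fouquet--Wan, Hsieh]\label{thm FW}
Let $\varphi$ be related to $f$.
\begin{itemize}
\item[\rm(i)] The characteristic ideal of $X(\varphi)$ is contained in $\sL_\fN(\varphi)^2\,\OO^\ur[[\Gamma]][1/p]$.
\item[\rm(ii)] The $\mu$-invariant of $\sL_\fN(\varphi)$ is zero.
\end{itemize}
\end{thm}

Part (i) is the restriction to the anticyclotomic line of the two-variable divisibility \cite[Thm.~4.41]{FW}. For the restriction see \cite[\S2]{Cas} and \cite[\S6.1]{JSW}. The hypotheses hold here: $\rb|_{G_K}$ is absolutely irreducible, $2$ and $p$ split, and the only non-split prime in the level is the simple factor $q_0$, which is ramified in $K$ and has $a_{q_0}(\varphi)=-q_0^{k/2-1}$. Neither ordinarity nor ramification of $\rb$ at $q_0$ is required. Part (ii) is \cite[Thm.~B]{Hs}.

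\subsection{Removing $p$ from the level}
Let $\TT_k$ be the $\OO$-algebra generated by the operators $r^{1-k/2}\sT_r$, $r\nmid Np$, on the related newforms of weight $k$.

\begin{lem}\label{weight}
For every $n$ there is $k$ such that $r^{1-k/2}\sT_r\mapsto a_r$ defines a homomorphism $\psi:\TT_k\to\OO/p^n$.
\end{lem}

\begin{proof}
If $p\nmid N$, take $k=2$. Let $p^a\,\|\,N$ with $a\ge1$. Consider automorphic forms on the definite quaternion algebra of discriminant $q_0$, with Eichler level $N/q_0p^a$. The form $f$ gives such an eigenform, non-zero modulo $\varpi$, with values in the module $\mathcal C$ of functions $\mathbb P^1(\Z/p^a)\to\OO/p^n$.

Let $d$ be a multiple of $2(p-1)p^{n-1}$. Let $\mathcal V$ be the lattice of homogeneous polynomials of degree $d$ in $F[x,y]$ that take integral values on $\Z_p^2$, with the action of $\GL_2(\Z_p)$ twisted by $\det^{-d/2}$. Evaluation at primitive vectors maps $\mathcal V$ equivariantly to the functions $\mathbb P^1(\Z_p)\to\OO/p^n$.

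For large $d$ the image contains $\mathcal C$. Indeed, choose $P\in\Q_p[t]$ that is congruent modulo $p^n$ on $\Z_p$ to the characteristic function of $p^a\Z_p$. For large $d$, the polynomial $y^dP(x/y)$ gives the characteristic function of one point of $\mathbb P^1(\Z/p^a)$, and its translates span $\mathcal C$.

The stabilizers have order prime to $p$, so taking automorphic forms is exact in the coefficients. Hence our eigenform lies in a subquotient of the forms with values in $\mathcal V$. By the Jacquet--Langlands correspondence, the Hecke algebra of the latter, localized at $\fm$, is $\TT_{d+2}$.
\end{proof}

\subsection{The index of the Heegner point}
The next proof passes through congruences by means of Fitting ideals, as in \cite{Sk} and \cite{Cas}. It ends with a computation modelled on \cite{JSW}.

\begin{prop}\label{heegner}
Suppose that $\Sel(f/K)\cong F/\OO\oplus B$ with $B$ finite, and that a generator $y_0$ of $H^1_f(K,T)$ is non-torsion at $v$. Then $y_K\doteq\varpi^Iy_0$ for an integer $I$ with
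$$2I\le\lg B+2\Theta(f,K).$$
\end{prop}

\begin{proof}
Let $\mathcal T$ be a deformation of $\rb|_{G_K}$ over a complete local Noetherian ring $R$, unramified outside $\Sigma\cup\{q_0\}$. Put $\mathcal W=\mathcal T\otimes_RR^\vee$. Let $\widetilde X(\mathcal T)$ be the Pontryagin dual of $H^1$ of the mapping fibre of
$$R\Gamma(G_{K,\Sigma\cup\{q_0\}},\mathcal W)\longrightarrow R\Gamma(K_v,\mathcal W).$$
This $H^1$ is an extension of the group of classes trivial at $v$ by $H^0(K_v,\mathcal W)$. Since $\rb|_{G_K}$ has no invariants, the construction with $Y^\vee$ in place of $R^\vee$ is right exact in the finite $R$-module $Y$. So $\widetilde X$ and its Fitting ideal commute with finite base change.

\emph{Related forms.} Let $\varphi$ be related to $f$. Form $\varphi^\Sigma$ by deleting the coefficients whose index is not prime to $\Sigma$, and put
$$\mathcal L(\varphi)=\sL_\fN(\varphi^\Sigma)\,\sL_{\bar\fN}(\varphi^\Sigma).$$
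Deleting the multiples of $\ell\ne p$ multiplies these two measures by the Euler factors at the two places above $\ell$, one each. Those Euler factors have $\mu$-invariant zero, since $\ell$ splits. Removing the local conditions above $\ell$ multiplies the characteristic ideal of $X(\varphi)$ by the same two factors \cite[\S2]{GV}, \cite[\S6.1]{JSW}. There is no local cohomology at $q_0$. So Theorem \ref{thm FW}(i) shows that $\mathcal L(\varphi)$ divides the Fitting ideal of $\widetilde X(T_\varphi[[\Gamma]])$ after inverting $p$. By Theorem \ref{thm FW}(ii) it does so integrally.

\emph{Passage to $f$.} Fix $n$, and take $k$ and $\psi$ from Lemma \ref{weight}. The forms $\varphi^\Sigma$ of weight $k$ are the specializations of one $\sq$-series with coefficients in $\TT_k$. Applying a linear map $\TT_k\to\OO$ to this series gives an integral form. So the $\mathcal L(\varphi)$ are the specializations of one element $\mathcal L\in(\TT_k\otimes\OO^\ur)[[\Gamma]]$, which is non-zero modulo the maximal ideal of $\TT_k\otimes\OO^\ur$.

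Let $\mathcal T_k$ be the Galois representation over $\TT_k$. Apply Weierstrass division by $\mathcal L$ to an element of the Fitting ideal of $\widetilde X(\mathcal T_k[[\Gamma]])$. The remainder vanishes at every $\varphi$, so it is zero. Thus $\mathcal L$ divides this Fitting ideal.

Now specialize by $\psi$ and the trivial character of $\Gamma$. By the $\sq$-expansion principle, $\mathcal L$ becomes $G_f[\fN]G_f[\bar\fN]$ modulo $p^n$. Since $n$ is arbitrary, Lemma \ref{log} gives
\begin{equation}\label{fitting}
2\sum_{\ell\in\Sigma}\ord P_\ell+2\ord\log_{\omega_f}y_K\le\lg\widetilde X(T).
\end{equation}

\emph{The length of $\widetilde X(T)$.} Let $\varpi^a$ exactly divide $y_0$ in $H^1_f(K_v,T)$ modulo torsion. By complex conjugation the same holds at $\bar v$. The classes in $\Sel(f/K)$ that vanish at $v$ form a group of length $\lg B+a$. Removing the condition at $\bar v$ adds at most $a+h_p$, since by global reciprocity the new classes annihilate $y_0$ at $\bar v$. Removing the conditions above $\ell\in\Sigma$, $\ell\ne p$, adds at most $2h_\ell$. The group $H^0(K_v,W)$ adds $h_p$. Hence
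$$\lg\widetilde X(T)\le\lg B+2a+2\sum_{\ell\in\Sigma}h_\ell.$$
By \eqref{fitting}, $y_K\ne0$. We have $\ord\log_{\omega_f}y_K=I+a+b(f)-e(f)$. Substituting this and \eqref{volume} in \eqref{fitting} gives the result.
\end{proof}

\section{The rank zero case}\label{rank zero}

\begin{thm}\label{BSD}
Let $f$ be a newform that satisfies {\rm(Im)} and has a neutral prime $q_0$. If $\Sel(f)=0$, then $L(f,1)\ne0$ and $\Delta(f)=0$.
\end{thm}

\begin{proof}
By the parity theorem \cite[Thm.~B]{Ne}, $f$ has root number $+1$. So $f^K$ has root number $-1$ for every field $K$ as in \S\ref{rank one}. By \cite[Thm.~B]{FH} we can choose such a $K$ with $L'(f^K,1)\ne0$.

By the theorems of Gross--Zagier and Kolyvagin--Logachev \cite{GZ,KL}, $A^K(\Q)$ has rank one over $\fo$ and $A^K$ has finite Tate--Shafarevich group. So $\Sel(f/K)\cong F/\OO\oplus B$ with $B$ finite, and a generator $y_0$ of $H^1_f(K,T)$ has sign $-1$. On an abelian variety with multiplication by a totally real field of degree equal to its dimension, a non-torsion algebraic point has non-zero $p$-adic logarithm along every eigen-differential \cite[Thm.~1.1]{BSW}. Thus $y_0$ is non-torsion at $v$, and Proposition \ref{heegner} applies.

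Put $\Theta=\Theta(f,K)=e(f)+\sum_\ell t_\ell(f)$, fix $j>I+\lg B+\Theta$, and let $n$ be large. By Lemma \ref{cheb}(ii), choose a prime $q\in\Lambda'_n$ of sign $-1$ at which $y_0$ is non-zero modulo $\varpi$. Let $g$ be given by Theorem \ref{compare} for $Q=q$. By Proposition \ref{reciprocity} and Theorem \ref{compare}(iii),
$$\ord\lambda(g,K)=\ord\lambda(1,q)=I.$$
The kernel of $\loc_q$ on $\Sel(f/K)[\varpi^j]\cong\OO_j\oplus B$ has length $\lg B$. By Theorem \ref{compare}(i) it is contained in $\Sel(g/K)$. So Theorem \ref{compare}(ii) and Propositions \ref{gross} and \ref{heegner} give $L(g/K,1)\ne0$ and
$$\Delta(g)+\Delta(g^K)\le2I-2\Theta-\lg B\le0.$$
Both terms on the left are non-negative by Proposition \ref{kato}. Hence $\Delta(g)=0$.

It remains to return to $f$. The local cohomology at $q$ has sign $-1$, so $\Sel(g)[\varpi^j]=\Sel(f)[\varpi^j]=0$. The prime $q$ is neutral for $g$, so $t_q(g)=0$. Thus $\Delta(g)=0$ says that
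$$\ord\bigl(L(g,1)/\Omega_g^+\bigr)=\Theta(g,K)=\Theta<j.$$
By Theorem \ref{compare}(iv), $\ord(L(f,1)/\Omega_f^+)=\Theta$. This is the assertion of the theorem.
\end{proof}

\section{The main result}

\begin{thm}\label{thm main}
Let $p\ge5$, and let $f$ be a newform of weight two, trivial character and level $N$ that satisfies {\rm(Im)}. Let $K$ be an imaginary quadratic field with $(D,N)=1$ that satisfies \eqref{heeg}. Then
$$\sM_\infty(f,K)=e(f)+\sum_{\ell\mid N^+}t_\ell(f).$$
The term $e(f)$ is zero unless $p^2\mid N$.
\end{thm}

\begin{proof}
Write $\Theta$ for the right side. Put $j=\Theta+1$ and let $n$ be large.

\emph{The upper bound.} Suppose that $\Sel_{1,Q}(T_1)$ contains a non-zero eigenclass $c$. Choose a new prime $q\in\Lambda'_n$ at which $c\ne0$. By global reciprocity with $c$, every class in $\Sel_{1,Qq}(T_1)$ vanishes at $q$. So this group is a proper subgroup of $\Sel_{1,Q}(T_1)$. Starting from $Q=1$, we find $Q$ with
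$$\Sel_{1,Q}(T_1)=0,\qquad\nu(Q)\le\dim\Sel_{1,1}(T_1).$$
Let $g$ be given by Theorem \ref{compare}. Then $\Sel(g)=\Sel(g^K)=0$, and any prime factor of $S$ is neutral for both $g$ and $g^K$. Theorem \ref{BSD} gives $L(g/K,1)\ne0$ and $\Delta(g)=\Delta(g^K)=0$. In particular $(g,K)$ is definite, so $\nu(Q)$ is odd. By Proposition \ref{gross} and Theorem \ref{compare},
$$\ord\lambda(1,Q)=\ord\lambda(g,K)=\Theta<j.$$
Proposition \ref{periods}(i) now gives $\sM_\infty\le\Theta$.

\emph{The lower bound.} We now know that $\sM_\infty<j$. Take $Q$ from Proposition \ref{periods}(ii). Since $\nu(Q)$ is bounded independently of $n$, Theorem \ref{compare} gives a newform $g$ with $\ord\lambda(g,K)=\sM_\infty$. By Propositions \ref{gross} and \ref{kato},
$$2\sM_\infty=2\Theta+\lg\Sel(g/K)+\Delta(g)+\Delta(g^K)\ge2\Theta.$$
The last assertion of the theorem is Lemma \ref{manin}.
\end{proof}

\begin{remark}
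Theorem \ref{thm main} contains \cite[Thm.~11.1]{SZ}. There $\rb$ is irreducible, its image has order divisible by $p$, and $p\,\|\,N$. Dickson's classification and the shape of $\rb$ on inertia at $p$ then give (Im). The remaining hypotheses there force $t_\ell(f)=0$ for all $\ell\mid N^+$.
\end{remark}

\section{Theorems for elliptic curves}

\subsection{Proof of Theorem \ref{thm E}}
Apply Theorem \ref{thm main} to the newform of $E$, with $\OO=\Z_p$ and $A=E$. Hypothesis (Im) is the surjectivity of $\rb_{E,p}$. Cyclic isogenies in the isogeny class of $E$ have degree prime to $p$, so parametrizations of minimal degree are surjective on $p$-adic Tate modules. Hence the classes of the introduction are those of \S\ref{classes}, and $e(f)=\ord_pc_E$. Finally, $t_\ell(f)=\ord_pc_\ell$. \qed

\subsection{Proof of Theorem \ref{thm mult}}
By Theorem \ref{thm E}, $\sM_\infty$ is finite, so $\kappa^\infty\ne\{0\}$. By definition, $\kappa\ne\{0\}$ if and only if $\sM_\infty=0$. Since $p\,\|\,N$, we have $p\nmid c_E$. Moreover $c_\ell=\ord_\ell(\Delta_E)$ at primes of split multiplicative reduction, and $c_\ell\le4$ at all other primes. This gives the criterion.

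It remains to see that surjectivity is automatic for $p=11$ and $p\ge17$. The image of inertia at $p$ contains a conjugate of the group of matrices $\mathrm{diag}(a,1)$. So by \cite[\S2]{Se}, a proper image lies in a Borel subgroup or in the normalizer of a split Cartan subgroup. In the first case $E$ has potentially good reduction at $p$ by \cite[Cor.~4.4]{Ma}. In the second case $E$ has complex multiplication by \cite{BPR}. Both contradict $p\,\|\,N$. \qed

\end{document}
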